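\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,tikz}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\wt{\widetilde}

\begin{document}

\title[Grid presentations of knot groups]{Grid presentations of knot groups and a converse to Weinbaum's theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Weinbaum proved that the group of a prime alternating knot, after a free product with $\Z$, has a small cancellation presentation of grid type. A meridian is a word of two letters in this presentation. Our main result is the converse: a nontrivial knot is prime and alternating if and only if its group acts freely on a product of two trees so that the two translation lengths of a meridian add up to at most two. This is a group-theoretic answer to Fox's question ``What is an alternating knot?'', and the number two is sharp. The hypothesis on the meridian is needed even for hyperbolic knots: we construct grid presentations for infinitely many non-alternating hyperbolic Montesinos knots. We also show that all but finitely many cables of a given nontrivial knot have no grid presentation.
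\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation: the reach of small cancellation theory}

Garoufalidis, Moffatt and Thurston \cite{GMT}, and independently Sakuma and Yokota \cite{SY}, proved that the ideal triangulations used in the study of the Volume Conjecture have no peripheral edges when they come from a reduced alternating diagram of a hyperbolic knot. The proof in \cite{GMT} rests on a theorem of Weinbaum \cite{Wn}: if $G$ is the group of a prime alternating knot, then the augmented Dehn presentation of $G*\Z$ is a \emph{grid presentation}. The relators are then squares, the peripheral subgroup preserves a plane tiled by these squares, and the meridian crosses one square diagonally.

It is known that the Dehn complex of a diagram is nonpositively curved only when the diagram is prime and alternating; see \cite[Prop.~II.5.43]{BH} and \cite{Wi}. That statement concerns one particular presentation, and says nothing about the other presentations of the same group. In this paper we ask which knot groups have a grid presentation at all, and whether such a presentation forces the knot to be alternating.

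\subsection{A group-theoretic characterisation of alternating knots}

Trees are simplicial, with edges of length one, and automorphisms are allowed to invert edges. Given actions of $G$ on trees $T_1$ and $T_2$, we write $\ell_i(g)$ for the translation length of $g$ on $T_i$. The action on $T_1\times T_2$ is \emph{free} if no nontrivial element fixes a point in both trees.

\begin{theorem}\label{thm.main}
Let $K\subset S^3$ be a nontrivial knot with group $G$ and meridian $\mu$. The following are equivalent.
\begin{enumerate}
\item[(a)] $K$ is prime and alternating.
\item[(b)] For some finitely generated free group $F$, the group $G*F$ has a grid presentation in which $\mu$ is a word of at most two letters.
\item[(c)] $G$ acts freely on a product of two trees with $\ell_1(\mu)+\ell_2(\mu)\le 2$.
\end{enumerate}
\end{theorem}

Fox asked for a description of alternating knots that does not mention diagrams. Greene \cite{Gr} and Howie \cite{Ho} gave topological answers in terms of spanning surfaces. Sakai \cite{Sa} gave one in terms of cubical decompositions of the exterior. Condition (c) involves only the pair $(G,\mu)$. It does not ask for a cocompact action, or for any embedding of a complex in the exterior.

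The last step of our proof is Greene's theorem, and the work lies in producing the spanning surfaces. The surfaces that one expects to be dual to the two trees are usually one-sided, and compressing a one-sided surface need not make it $\pi_1$-injective. We therefore start from two-sided surfaces, build spanning surfaces beside them, and control the Euler characteristics by a count in the universal cover.

\begin{remark}
The bound in (c) cannot be raised to three. The torus knot group $\langle x,y\mid x^p=y^q\rangle$ acts freely on the product of its Bass--Serre tree and the line given by abelianisation. The meridian has translation lengths $2$ and $1$, and the knot is not alternating when $p,q\ge3$.
\end{remark}

\subsection{Non-alternating knots}

One might hope to drop the condition on the meridian for hyperbolic knots. This is not possible. Write $M(r_1,\dots,r_n;e)$ for the Montesinos link formed from rational tangles of slopes $r_1,\dots,r_n$ and $e$ horizontal half twists.

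\begin{theorem}\label{thm.mont}
Let $m\ge2$ and $0<r_1,\dots,r_{2m}<1/2$, and suppose that $K=M(r_1,\dots,r_{2m};-m)$ is a knot. Then $K$ is hyperbolic and not alternating, and its exterior is homotopy equivalent to a compact nonpositively curved VH-complex. In particular $G*F$ has a grid presentation for some free group $F$.
\end{theorem}

For example, taking $m\ge3$ odd and all $r_i=1/3$ gives a knot, of determinant $3^{2m-1}m$. We know of no earlier non-alternating hyperbolic knot with a grid presentation. For other hyperbolic $3$-manifolds, square complexes are known from right-angled ideal polyhedra \cite{CDW} and for punctured torus bundles \cite{BK}. The groups in Theorem~\ref{thm.mont} are also systolic, by the theorem of Elsner and Przytycki on VH-complexes \cite{EP}.

Some knots have no grid presentation, whatever the length of the meridian.

\begin{theorem}\label{thm.cable}
Let $K$ be the cable of a nontrivial knot $J$ with slope $p/q$, where $q\ge2$. If the group of $K$ acts freely on a product of two trees, then $p/q$ is a boundary slope of $J$. Hence $G*F$ has a grid presentation for at most finitely many cables of $J$, and for none if $J$ is a two-bridge knot.
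\end{theorem}

For graph manifolds, related obstructions are due to Hagen and Przytycki \cite{HP}. We do not decide whether every hyperbolic knot has a grid presentation, we do not treat square presentations that lack a two-colouring, and we prove nothing about the Volume Conjecture itself.

\section{Grid presentations and trees}

\subsection{Grid presentations and VH-complexes}

We use the small cancellation condition in the form in which it is applied in \cite[Sec.~2.2]{GMT}.

\begin{definition}
A finite presentation is a \emph{grid presentation} if its generators are coloured black and white, each relator has the form $xy^{-1}x'y'^{-1}$ with $x,x'$ black and $y,y'$ white, and no two-letter word occurs twice in the cyclic relators and their inverses.
\end{definition}

Such a presentation satisfies $C''(4)$ and $T(4)$. A \emph{VH-complex} is a square complex whose edges are coloured black and white, with the colours alternating around each square. Its vertex links are bipartite graphs. So it is nonpositively curved exactly when no link has a double edge. The following lemma is standard; see \cite{Wi}.

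\begin{lemma}\label{lem.grid}
{\rm(a)} If $G$ is the fundamental group of a compact nonpositively curved VH-complex, then $G*F$ has a grid presentation for some free group $F$.

{\rm(b)} A group with a grid presentation acts freely on a product of two trees, and $\ell_1(g)+\ell_2(g)$ is at most the word length of $g$.
\end{lemma}

\begin{proof}
(a) Divide each square into four. Every new edge has exactly one endpoint at the midpoint of an old edge; orient it towards that endpoint. Now identify all the vertices. This adds a free factor, and the squares give relators of the required form. The link of the single vertex is the disjoint union of the previous links, so it has no double edge.

(b) The presentation complex is a nonpositively curved VH-complex. In its universal cover, the hyperplanes dual to edges of one colour are disjoint, and so are dual to a tree. The combinatorial distance between two vertices is the sum of their distances in the two trees. This gives the bound. An element with a fixed point in both trees has bounded orbits in a complete CAT(0) space. It therefore has a fixed point there, and is trivial.
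\end{proof}

\subsection{Free actions on a product of two trees}

\begin{lemma}\label{lem.trees}
Let $G$ act freely on $T_1\times T_2$.
\begin{enumerate}
\item[(a)] A subgroup that fixes a point of one tree acts freely on the other, and so is free.
\item[(b)] An element that is hyperbolic in both trees has abelian centraliser.
\item[(c)] A subgroup $P\cong\Z^2$ preserves a line in each $T_i$ and translates it by a nonzero homomorphism $\phi_i\colon P\to\Z$. The map $(\phi_1,\phi_2)$ is injective.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is immediate. The centraliser of a hyperbolic element acts on its axis by translations. In (b) this gives a homomorphism from the centraliser to $\Z^2$, which is injective because the action is free.

For (c), suppose that every element of $P$ is elliptic in $T_1$. Then every nontrivial element is hyperbolic in $T_2$, and translation along their common axis embeds $P$ in $\Z$. This is impossible. So $P$ contains an element that is hyperbolic in $T_1$, and likewise in $T_2$. Their axes are the required lines.
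\end{proof}

\subsection{Dual surfaces}\label{sub.dual}

Let $E$ be the exterior of a nontrivial knot, with universal cover $\wt E$, and let $G=\pi_1E$ act freely on $T_1\times T_2$. Apply Lemma~\ref{lem.trees}(c) to $P=\pi_1\partial E$, and fix a flat metric on $\partial E$. The barycentric subdivision $T_i'$ of $T_i$ has no inversions.

\begin{lemma}\label{lem.dual}
There is an equivariant map $f_i\colon\wt E\to T_i'$ that sends each boundary plane affinely onto a line, with the following property. The preimage $\wt S_i$ of the midpoints of the edges of $T'_i$ covers a two-sided surface $S_i\subset E$ whose components are $\pi_1$-injective and $\partial$-incompressible. No component is closed, and $\partial S_i$ is a nonempty family of straight curves of slope $\ker\phi_i$.
\end{lemma}

\begin{proof}
Define $f_i$ on the boundary planes using $\phi_i$, extend it equivariantly, and make it transverse to the midpoints. Stallings' compression argument \cite[Sec.~2]{Sh} removes spheres and makes every component $\pi_1$-injective. It changes $f_i$ only in the interior. The group of a component fixes a point of $T_i$, so it is free by Lemma~\ref{lem.trees}(a). Thus no component is closed.

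A $\partial$-compressible component would be a boundary-parallel annulus. It would lift to a strip whose two edges lie in one boundary plane. But $f_i$ is constant on the strip, and takes different values on different lines of $\partial\wt S_i$ in that plane.
\end{proof}

Each component of $\wt E\setminus\wt S_i$ maps into the star of a vertex of $T_i'$. We say that it has \emph{type $1$} if this is a vertex of $T_i$, and \emph{type $0$} if it is the midpoint of an edge of $T_i$. Every component of $\wt S_i$ has one side of each type, and we \emph{label} it by the vertex of $T_i$ on its type $1$ side. The surfaces that bound a given type $0$ component thus carry at most two labels, the two ends of an edge of $T_i$.

\subsection{Proof of Theorem~\ref{thm.cable}}

The group of $K$ is an amalgam of the group of $J$ and the group of a cable space. The latter is nonabelian, and the curve $h$ of slope $p/q$ on the boundary of the exterior of $J$ is central in it. By Lemma~\ref{lem.trees}(b), $h$ is elliptic in one of the trees. Lemma~\ref{lem.dual}, applied to $J$, gives an essential surface of slope $p/q$.

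A knot has finitely many boundary slopes \cite{Ha}, and those of a two-bridge knot are integers \cite{HT}. The last assertion now follows from Lemma~\ref{lem.grid}(b). \qed

\section{Short meridians}\label{sec.short}

In this section $K$ satisfies condition (c) of Theorem~\ref{thm.main}, and $S_1,S_2$ are the surfaces of Lemma~\ref{lem.dual}.

\subsection{The meridian is hyperbolic in both trees}

\begin{lemma}\label{lem.11}
We have $\ell_1(\mu)=\ell_2(\mu)=1$, and $K$ is prime.
\end{lemma}

\begin{proof}
Suppose that $\ell_1(\mu)=0$, so that $S_1$ has meridional boundary. Each component of $S_1$ caps off to a closed surface in $S^3$, and so separates $E$. Hence some component $R$ of $E$ cut along $S_1$ is adjacent to just one component $\Sigma$ of $S_1$. The rest of $\partial R$ consists of $k\ge1$ annuli, surrounding $k$ arcs of $K$. Let $\mu_1,\dots,\mu_k$ be their cores. Close up the $j$th arc of $K$ by a path that runs just outside the capped-off $\Sigma$. The resulting loop misses $R$, and links $\mu_j$ and no other $\mu_i$. So the $\mu_j$ are linearly independent in $H_1(R;\Z/2)$.

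The group $\pi_1R$ injects into $G$ and acts freely on $T_2$. The quotient of its minimal subtree is a finite graph $\Gamma$ with $\pi_1\Gamma=\pi_1R$. This graph has at least $k$ edges, and the $\mu_j$ are reduced loops in it of total length at most $2k$. If together they crossed every edge at least twice, they would cross every edge exactly twice, and their sum would vanish mod $2$. So some edge $e$ is crossed at most once.

Choose a map $R\to\Gamma$ that induces the identification of fundamental groups, and that sends each annulus to the corresponding reduced loop by first projecting to the core. After compressions in the interior of $R$, the preimage of the midpoint of $e$ is a union of discs.

If $e$ is crossed once, then one of these discs meets the annuli in a single spanning arc. It is a $\partial$-compressing disc for $\Sigma$, which is impossible. If $e$ is not crossed, then all the discs have boundary in the incompressible surface $\Sigma$, so they are boundary-parallel in $R$. Every loop in $R$ can then be homotoped off them. This is also impossible, since $e$ lies on a reduced loop of $\Gamma$.

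Thus $\ell_1(\mu)\ge1$, and by symmetry $\ell_2(\mu)\ge1$. By Lemma~\ref{lem.trees}(b) the centraliser of $\mu$ is abelian. For a composite knot it contains the nonabelian group of a composing space.
\end{proof}

\subsection{A decomposition into balls}

By Lemma~\ref{lem.11}, each $\partial S_i$ consists of two parallel curves of integral slope. The two slopes are different, by Lemma~\ref{lem.trees}(c). Let $N\ge1$ be their difference in absolute value. Then $\partial S_1\cup\partial S_2$ has $4N$ crossing points and cuts $\partial E$ into $4N$ \emph{boundary squares}.

Call the pieces of either surface cut along the other \emph{faces}, and the pieces of $E$ cut along both surfaces \emph{regions}.

\begin{lemma}\label{lem.balls}
After an isotopy supported in the interior of $E$, the intersection $S_1\cap S_2$ consists of $2N$ arcs, every face is a disc, and every region is a ball.
\end{lemma}

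\begin{proof}
A loop in $S_1\cap S_2$, in a face, or in a region is elliptic in both trees. So it is null-homotopic in $E$. In particular every circle of $S_1\cap S_2$ bounds discs in both surfaces. Since $E$ is irreducible, we can remove these circles by an isotopy of $S_2$, changing $f_2$ accordingly.

A face is now obtained by cutting a $\pi_1$-injective surface along arcs. It is therefore $\pi_1$-injective in $E$, hence simply connected, hence a disc. A region is obtained by cutting $E$ along $S_1$ and then along discs. It too is $\pi_1$-injective and simply connected, so its boundary consists of spheres. Push such a sphere slightly into the region. It bounds a ball in $E$ that misses the connected set $\partial E\cup S_1\cup S_2$. So the region is a ball.
\end{proof}

A region has a type $(j,k)\in\{0,1\}^2$, where $j$ is its type for $S_1$ and $k$ is its type for $S_2$. We write
\begin{itemize}
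\item $n_{jk}$ for the number of regions of type $(j,k)$;
\item $s_k$ for the number of faces of $S_1$ between a region of type $(0,k)$ and one of type $(1,k)$;
\item $t_j$ for the number of faces of $S_2$ between a region of type $(j,0)$ and one of type $(j,1)$.
\end{itemize}

Collapsing the boundary squares of a region gives a cell decomposition of the sphere with $4$-valent vertices. So a region with $v$ boundary squares has $v+2$ faces. There are $N$ boundary squares of each type, and therefore
\begin{equation}\label{eq.euler}
s_k+t_j=N+2n_{jk}.
\end{equation}
The next two lemmas compare the number
\[
Q=\tfrac12(s_1+t_1)+s_0+t_0-\tfrac52N
\]
first with the action on the trees and then with a pair of spanning surfaces.

\begin{lemma}\label{lem.Q}
$Q\ge1$.
\end{lemma}

\begin{proof}
For a vertex $x$ of $T_i$, let $U_i(x)$ be the union of the closures of those components of $\wt E\setminus\wt S_i$ that correspond to $x$ or to the midpoint of an edge at $x$. For a pair of vertices $x=(x_1,x_2)$ put $C(x)=U_1(x_1)\cap U_2(x_2)$. This is a $3$-manifold, made of lifts of regions.

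We claim that every component of $C(x)$ is simply connected. Cutting a simply connected manifold along simply connected two-sided hypersurfaces leaves simply connected pieces. The components of $\wt S_1$ are simply connected, so the components of $U_1(x_1)$ are too. They meet $\wt S_2$ in pieces obtained by cutting simply connected surfaces along arcs. These pieces are simply connected, and cutting along some of them gives the components of $C(x)$. This proves the claim.

Now count incidences. A lifted region of type $(j,k)$ lies in $C(x)$ for exactly $2^{2-j-k}$ pairs $x$. A lifted face has $C(x)$ on both sides for two pairs $x$ if it is counted by $s_0$ or $t_0$, and for one pair if it is counted by $s_1$ or $t_1$. A lifted arc is surrounded by $C(x)$ for exactly one pair.

The group $G$ acts freely on the set of pairs $x$. Hence each $C(x)$ is a finite union of lifted regions, and only finitely many orbits of pairs have $C(x)\neq\emptyset$. Summing over these orbits gives
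\[
\sum_x\chi(C(x))=(n_{11}+2n_{01}+2n_{10}+4n_{00})-(s_1+t_1+2s_0+2t_0)+2N .
\]
By \eqref{eq.euler} the right side equals $Q$. A compact simply connected $3$-manifold with nonempty boundary has positive Euler characteristic, so the left side is at least $1$.
\end{proof}

\subsection{Spanning surfaces}

\begin{lemma}\label{lem.span}
There are connected spanning surfaces $B$ and $W$ for $K$, with the slopes of $S_1$ and $S_2$, such that
\[
\chi(B)+\chi(W)+\tfrac12N\ge Q.
\]
\end{lemma}

\begin{proof}
The curves $\partial S_1$ cut $\partial E$ into two annuli, one of each type. Let $\gamma$ be the core of the annulus of type $0$. It crosses each boundary square of type $(0,0)$ or $(0,1)$ in one arc. We build $B$ with boundary $\gamma$.

Let $Z$ be a region of type $(0,0)$. After lifting $Z$, its faces in $S_1$ carry two labels. The two such faces adjacent to any boundary square have different labels, because $f_1$ is affine on the boundary. Choose a label that is carried by at least half of these faces.

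For each face with the chosen label, take the boundary of a regular neighbourhood of that face in $\partial Z$. These circles are disjoint. Together they cross each boundary square of $Z$ exactly once, and we arrange that they do so along $\gamma$. Span them by disjoint discs in $Z$. Over all regions of type $(0,0)$ this produces at least $s_0/2$ discs.

Each face of $S_2$ counted by $t_0$ lies on exactly one region of type $(0,0)$. So it now carries a family of disjoint arcs, which join its points of $\gamma$ in pairs. The other side of the face lies on a region of type $(0,1)$. On the boundary of each region of type $(0,1)$, these arcs and the arcs of $\gamma$ form a nonempty family of disjoint circles. Span them by disjoint discs in that region. This produces at least $n_{01}$ further discs.

The union of all the discs is a properly embedded surface $B$ with boundary $\gamma$. It is connected, since every disc meets $\gamma$. The discs are glued along the arcs of $B\cap S_2$. There are $N$ of these arcs, because $\gamma$ meets $\partial S_2$ in $2N$ points. Hence
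\[
\chi(B)\ge\tfrac12s_0+n_{01}-N .
\]
Exchanging the two trees gives $W$, with $\chi(W)\ge\frac12t_0+n_{10}-N$. By \eqref{eq.euler} we have $n_{01}+n_{10}=\frac12(s_0+s_1+t_0+t_1)-N$. Adding the two inequalities proves the lemma.
\end{proof}

\subsection{Proof of Theorem~\ref{thm.main}}

We recall two results. A connected spanning surface $S$ for a knot carries the Gordon--Litherland form on $H_1(S)$. This form is nondegenerate, and its signature $\sigma(S)$ satisfies the following formula \cite{GL}: if the slopes of $S$ and $S'$ differ by $N$, then $|\sigma(S)-\sigma(S')|=N/2$.

\begin{theorem}[{\cite[Thm.~1.1]{Gr}}]\label{thm.greene}
A knot in $S^3$ that bounds both a positive definite and a negative definite spanning surface is alternating.
\end{theorem}

That (a) implies (b) is Weinbaum's theorem, with $F=\Z$. Indeed, in the augmented Dehn presentation a meridian is $X_aX_b^{-1}$, where $a$ and $b$ are adjacent regions of the diagram \cite[Sec.~2.1]{GMT}. That (b) implies (c) is Lemma~\ref{lem.grid}(b).

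Assume (c). Then $K$ is prime by Lemma~\ref{lem.11}. Let $B$ and $W$ be given by Lemma~\ref{lem.span}, and put
\[
\delta=b_1(B)+b_1(W)-|\sigma(B)-\sigma(W)|=2-\bigl(\chi(B)+\chi(W)+\tfrac12N\bigr).
\]
The first expression is a nonnegative even integer, because both forms are nondegenerate. The second is at most $1$, by Lemmas~\ref{lem.Q} and~\ref{lem.span}. So $\delta=0$, and the two forms are definite of opposite signs. By Theorem~\ref{thm.greene}, $K$ is alternating. \qed

\begin{remark}
The equation $\delta=0$ is also Howie's criterion \cite{Ho}, which could be used in place of Theorem~\ref{thm.greene}.
\end{remark}

\section{Montesinos knots}

Let $K$ be as in Theorem~\ref{thm.mont}, and put $n=2m\ge4$. We construct two surfaces $B$ and $W$ that cut the exterior into balls, and then check the link condition for the dual square complex. Both surfaces are of the kind described by Hatcher and Oertel \cite{HO}, although we do not use their classification. The surface $W$ has many sheets, and they are divided between two possible saddles, as in \cite{HT}. The point of the construction is to make this division differently in each tangle.

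\subsection{The tangles}\label{sub.tangles}

Let $\Sigma$ be the quotient of $\R^2$ by the group generated by the half turns about the points of $\Z^2$. It is a sphere with four marked points, made of a \emph{front} and a \emph{back} square. The squares are glued along their top, bottom, left and right edges. The line $x=1/2$ projects to a circle, the \emph{axis}, which divides $\Sigma$ into a left disc and a right disc.

Let $\alpha$ and $\beta$ be the images of the lines $y=x/2$ and $y=(x+1)/2$. These two arcs cut each square into a \emph{top}, a \emph{middle} and a \emph{bottom}. They also cut the left and right edges into upper and lower halves. See Figure~\ref{fig.pillow}.

\begin{figure}[ht]
\begin{center}
\begin{tikzpicture}[scale=4]
\draw (0,0) rectangle (1,1);
\draw[dotted] (.5,0)--(.5,1);
\draw[very thick] (0,0)--(1,.5) node[right]{$\alpha$};
\draw[very thick] (1,1)--(0,.5) node[left]{$\beta$};
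\node at (.22,.85) {\small top};
\node at (.26,.38) {\small middle};
\node at (.76,.13) {\small bottom};
\node at (.5,-.12) {front};
\begin{scope}[xshift=1.6cm]
\draw (0,0) rectangle (1,1);
\draw[dotted] (.5,0)--(.5,1);
\draw[very thick] (0,1)--(1,.5) node[right]{$\alpha$};
\draw[very thick] (1,0)--(0,.5) node[left]{$\beta$};
\node at (.78,.85) {\small top};
\node at (.26,.62) {\small middle};
\node at (.24,.13) {\small bottom};
\node at (.5,-.12) {back};
\end{scope}
\end{tikzpicture}
\end{center}
\caption{The two squares of $\Sigma$, both seen from the front. The axis is dotted.}
\label{fig.pillow}
\end{figure}

Since $0<r_i<1/2$, the standard alternating diagram of the $i$th tangle is obtained from a rational tangle diagram $D_i$ by twisting the two top ends twice. The diagram $D_i$ is connected and alternating, and has at least one crossing. Any two of its regions share at most one edge, as one sees by adding its crossings one at a time. Colour its top and bottom regions white and its left and right regions black.

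We regard the tangle as an inner ball containing $D_i$, together with a collar $\Sigma\times[1,2]$ in which the four strings are vertical. The outer boundary is $\Sigma\times\{2\}$. The two extra crossings are absorbed into the identification of $\Sigma\times\{1\}$ with the boundary of the inner ball. So the white checkerboard surface of $D_i$ ends on the top and bottom edges, and the black one ends on $\alpha\cup\beta$. We write $\mathsf t$ and $\mathsf b$ for the top and bottom regions of $D_i$, and $\mathsf a$ and $\mathsf c$ for the black regions that end on $\alpha$ and $\beta$.

The checkerboard surfaces cut the inner ball into two balls $P_i$ and $P_i'$. We name them so that $P_i$ meets $\Sigma\times\{1\}$ in the front middle, the back top and the back bottom. Then $P_i'$ meets it in the back middle, the front top and the front bottom.

\begin{lemma}\label{lem.inner}
In each of $P_i$ and $P_i'$, two faces meet along at most one crossing arc. In $P_i$ there is no crossing arc between $\mathsf t$ and $\mathsf a$, or between $\mathsf b$ and $\mathsf c$. In $P_i'$ there is none between $\mathsf t$ and $\mathsf c$, or between $\mathsf b$ and $\mathsf a$.
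\end{lemma}

\begin{proof}
We use the usual description of the two polyhedra of an alternating diagram \cite{Me}. Each edge of the diagram gives one edge of each polyhedron, between the same two regions. In one polyhedron this is the crossing arc at the overcrossing end of the edge, and in the other it is the crossing arc at the undercrossing end. This proves the first statement. It also shows that each of the four ends of $D_i$ gives a crossing arc of $D_i$ in exactly one of $P_i$ and $P'_i$. The two balls alternate as we go around the four ends.

It remains to place one end. The only edge between $\mathsf t$ and $\mathsf a$ runs from $D_i$ to the first of the two extra crossings. At that crossing, the black surface of the full tangle diagram would pass from slope $1/2$ to slope $1$. It would do so by a saddle over the parallelogram with vertices $(0,0)$, $(2,1)$, $(3,2)$, $(1,1)$, which has the top edge as a diagonal. Under this saddle, the wedge between $\mathsf t$ and $\mathsf a$ lies over the triangle with vertices $(0,0)$, $(2,1)$, $(1,1)$. This triangle contains the back top, so the wedge belongs to $P_i$. Hence in $P_i$ the edge between $\mathsf t$ and $\mathsf a$ is the arc of the extra crossing, and is not a crossing arc of $D_i$.
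\end{proof}

\subsection{The two surfaces}

The pair $(S^3,K)$ is assembled by gluing the right disc of the $i$th tangle to the left disc of the next, cyclically. We place all $-m$ half twists in the gluing of tangle $n$ to tangle $1$. The axes of all the tangles are identified to a single circle in $S^3$. Under the first $n-1$ gluings, front is matched with front and upper with upper.

In each tangle, let $B$ be the black surface of $D_i$ together with $(\alpha\cup\beta)\times[1,2]$. The arcs $\alpha\cup\beta$ meet the axis in four points. They meet each of the two discs in one arc crossing its edge and two arcs ending at its marked points. The patterns on the right and left discs agree after the axis is slid along itself through a quarter of its length. These $2m$ quarter turns are cancelled by the $-m$ half twists; this is the gluing condition $n\cdot\frac12-m=0$ of \cite{HO}. So the pieces fit together to form an embedded surface $B$, which crosses the axis in four points.

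Put $d=2n+1$. In each inner ball, let $W$ consist of $d$ parallel copies of the white surface. (If that surface is one-sided, this means the surface itself and $n$ parallel copies of the frontier of its neighbourhood.) On $\Sigma\times\{2\}$, let $W$ consist of $d$ parallel copies of the left and right edges, numbered $1,\dots,d$ from front to back.

In the collar these arcs are joined by $d$ disjoint saddles, which we call \emph{sheets}. A \emph{front sheet} is a graph over the front square. Its left and right sides are at level $2$, its top and bottom sides are at level $1$, and its corners run along the strings. A \emph{back sheet} is defined in the same way over the back square. We make the following choice:
\begin{center}
in tangle $i$, sheets $1,\dots,i$ are front sheets and sheets $i+1,\dots,d$ are back sheets.
\end{center}
Sheets $1$ and $d$ are the highest over their squares, and sheets $i$ and $i+1$ are the lowest. The pieces fit together to form a surface $W$.

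Let \emph{slot $j$} be the space between copies $j$ and $j+1$ of the left or right edge. The first $n-1$ gluings preserve the numbers of sheets and slots. The last gluing either preserves them or reverses their order, in which case it sends slot $j$ to slot $d-j$.

Each sheet meets $B$ in two arcs, one over $\alpha$ and one over $\beta$. Each of these runs from $K$ to level $2$, where it joins a similar arc from the adjacent tangle. So $B\cap W$ consists of arcs with both ends on $K$: the arcs just described, and $d$ copies of each crossing arc of each $D_i$.

\subsection{Faces and regions}

The surface $B$ cuts each sheet into a top, a middle and a bottom. A top continues into a copy of $\mathsf t$, and a bottom continues into a copy of $\mathsf b$. A top or a bottom touches just one half-edge at level $2$. A middle touches one half-edge on each side. Figure~\ref{fig.pillow} shows that a front middle runs from the lower left to the upper right, and a back middle from the upper left to the lower right. Hence:
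\begin{equation}\label{eq.break}
\parbox{0.8\textwidth}{for $1\le i<n$, a middle in tangle $i$ is never joined to a middle in tangle $i+1$ when both are front middles or both are back middles.}
\end{equation}

\begin{lemma}\label{lem.faces}
The faces of $B$ and $W$ are discs.
\end{lemma}

\begin{proof}
A face of $W$ that enters the collars is a chain of discs, glued along half-edges. If the chain closed up, it would consist of middles passing through all the tangles in turn. But a sheet with number $j\ge3$ is a back sheet in tangles $1$ and $2$, and a sheet with $j\le2$ is a front sheet in tangles $3$ and $4$. This contradicts \eqref{eq.break}. The other faces of $W$ are copies of white regions of the $D_i$.

The sheets cut the rectangle $\alpha\times[1,2]$ into $d+1$ discs: two that meet the axis, and one for each slot. In tangle $i$, the disc for slot $i$ continues into $\mathsf a$. The same holds for $\beta$ and $\mathsf c$. The discs that meet the axis fit together, as sectors around the four points of $B$ on the axis, to form four discs. We call these the \emph{axis faces}. The discs for the slots are glued in pairs, along one arc each. The other faces of $B$ are black regions of the $D_i$, or bigons between parallel copies of a crossing arc.
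\end{proof}

Call a face of a region a \emph{bigon} if it is bounded by two arcs of $B\cap W$ and two segments of $K$. In the next lemma a region is regarded as an abstract ball, so the two sides of a face count as different faces.

\begin{lemma}\label{lem.regions}
Every region is a ball in which any two faces meet along at most one arc of $B\cap W$.
\end{lemma}

\begin{proof}
In tangle $i$, the part of the collar outside $W$ has three kinds of component:
\begin{itemize}
\item a product between two consecutive front sheets, or between two consecutive back sheets;
\item a lower part, beneath sheets $i$ and $i+1$, which meets level $2$ in slot $i$;
\item an upper part, above sheets $1$ and $d$, which contains the axis.
\end{itemize}
The surface $B$ cuts each product into a top, a middle and a bottom. It cuts the lower part into two balls, which extend $P_i$ and $P_i'$, and we keep the same names for the extended balls. Each of them meets one half of slot $i$ on the left and one half on the right.

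It follows that a region which enters the collars but misses the axis is a chain of product pieces and balls $P_i$, $P'_i$, glued along half-slots. We claim that such a chain does not close up, and contains at most one of the balls $P_i$, $P'_i$.

The numbers $1,\dots,n,d-1,\dots,d-n$ are distinct. So a chain that leaves $P_i$ or $P_i'$ must go all the way around the cycle of tangles before it can meet another such ball. If $i\le2$, it passes through tangles $3$ and $4$ in slot $i$, which lies between front sheets in both. If $i\ge3$, it passes through tangles $1$ and $2$ in slot $i$ or $d-i$, which lies between back sheets in both. Either case contradicts \eqref{eq.break}. A closed chain of product pieces is excluded in the same way. This proves the claim, and leaves three kinds of region.

\smallskip
\noindent{\bf Product regions:}
These have the form (face of $W$)$\times I$, and include those that lie within an inner ball. Such a region is a ball with two faces in $W$. Its other faces are bigons, each of which meets each of those two faces once.

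\smallskip
\noindent{\bf Regions containing $P_i$ or $P_i'$:}
Such a region is obtained by attaching two products along discs, so it is a ball. Consider $P_i$. The inner faces extend into the collar, and the collar adds one face $\mathsf m$, the middle of sheet $i$. The face $\mathsf m$ meets each of $\mathsf a$ and $\mathsf c$ once. The top of sheet $i+1$ extends $\mathsf t$, and adds one arc between $\mathsf t$ and $\mathsf a$. The bottom of sheet $i+1$ extends $\mathsf b$, and adds one arc between $\mathsf b$ and $\mathsf c$. By Lemma~\ref{lem.inner}, these two pairs of faces did not meet before.

The product attached on the right extends $\mathsf m$, $\mathsf t$, $\mathsf a$ and the two arcs between them. Its other faces are new bigons, each of which meets $\mathsf m$ once and $\mathsf t$ once. The product on the left does the same with $\mathsf m$, $\mathsf b$, $\mathsf c$. So no two faces meet twice. For $P_i'$ the new face is the middle of sheet $i+1$. The other new arcs lie between $\mathsf t$ and $\mathsf c$ and between $\mathsf b$ and $\mathsf a$, and Lemma~\ref{lem.inner} applies again.

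\smallskip
\noindent{\bf Regions meeting the axis:}
The surface $B$ cuts the upper part of each collar into four balls. They lie over the front middle, the two tops, the back middle and the two bottoms. The ball over the tops continues into a product $\mathsf t\times I$, and the ball over the bottoms into a product $\mathsf b\times I$.

A region consists of $n$ of these balls, one from each tangle, glued cyclically around a segment of the axis. So it is a ball. Because of the quarter turn at each gluing, the balls over middles alternate with the others. Each of the $m$ middles joins a top or a bottom in each of the two adjacent tangles, and these form faces $Z_1,\dots,Z_m$ in $W$.

The region has two axis faces, and each $Z_k$ meets each of them once. The remaining faces are bigons in the products $\mathsf t\times I$ and $\mathsf b\times I$. Each of these meets $Z_k$ once and $Z_{k+1}$ once, for some $k$ modulo $m$. Since $m\ge2$, the faces $Z_k$ and $Z_{k+1}$ are different. So again no two faces meet twice.
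\end{proof}

\subsection{Proof of Theorem~\ref{thm.mont}}

Let $X$ be the complex dual to $B\cup W$. It has a vertex for each region, an edge for each face and a square for each arc of $B\cap W$. Colour an edge black or white according as its face lies in $B$ or in $W$. Then $X$ is a compact VH-complex.

The regions, faces and arcs are contractible, by Lemmas~\ref{lem.faces} and~\ref{lem.regions}. So $X$ is homotopy equivalent to the exterior of $K$. The link of a vertex has a vertex for each face of the corresponding region, and an edge for each arc on its boundary. By Lemma~\ref{lem.regions} it has no double edge. Hence $X$ is nonpositively curved, and Lemma~\ref{lem.grid}(a) gives the grid presentation.

Finally, $K$ is a Montesinos knot with at least four non-integral tangles, so it is hyperbolic \cite{Oe}. Subtracting $1$ from $m$ of the slopes absorbs the half twists. This gives a reduced Montesinos diagram with $m\ge2$ tangles of each sign. That diagram is prime and non-alternating, and it realises the crossing number \cite{LT}. The span of the Jones polynomial is therefore smaller than the crossing number, so $K$ is not alternating. \qed

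\begin{remark}
The construction of $X$ used only the properties of the $D_i$ listed in Section~\ref{sub.tangles}. It therefore applies to any connected alternating tangle diagrams of the same handedness, with at least one crossing, in which two regions share at most one edge.
\end{remark}

\end{document}
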